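# Canonical form of modules over Jacobian algebras of closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper concerns the Jacobian algebras of closed punctured surfaces and, more generally, the weighted surface algebras of Erdmann and Skowroński. They are known to be tame by a degeneration argument, which does not produce their indecomposable modules. We classify these modules in characteristic different from two, under a mild hyperbolicity condition. They correspond to closed geodesics with an indecomposable local system on a compact hyperbolic orbifold, with one such pair removed for each vertex of the quiver.

We also give a canonical form for each module. As applications, we describe the Auslander–Reiten translation, duality and the $E$-invariant in terms of geodesics.

## 1. Introduction

A triangulation of a marked surface determines a quiver with potential [LF], and hence a Jacobian algebra. If the surface has non-empty boundary, the indecomposable modules are described by curves on it [ABCP, BZ, QZ, AP]. In that case the triangulation can be chosen so that the algebra is gentle or skewed-gentle, and the theory of strings and bands applies.

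Closed surfaces give algebras of a different kind. They are symmetric [Lad], and they belong to the class of **weighted surface algebras** [ES]. The smallest algebras with relations of this shape are the local algebras of quaternion type

$$k\langle\alpha,\beta\rangle\big/\big(\alpha^2-(\beta\alpha)^{\mu-1}\beta,\ \ \beta^2-(\alpha\beta)^{\mu-1}\alpha,\ \ \alpha^2\beta,\ \ \beta^2\alpha\big),\qquad \mu\ge2. \tag{1.1}$$

Tameness was proved in [GLS, ES] by degenerating to special biserial algebras. A degeneration bounds the number of parameters but does not identify the modules, and to our knowledge their classification has remained open. We give the following answer.

**Theorem 1.1.** *Let $k$ be an algebraically closed field of characteristic different from $2$, and let $\Lambda$ be a weighted surface algebra satisfying condition (H) of §2.1. There are a compact hyperbolic orbifold $\mathcal O$, a closed geodesic $\ell_i$ for each vertex $i$ of the quiver, and a one-to-one correspondence $(\ell,V)\mapsto M(\ell,V)$*

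$$\left\{\begin{matrix}\textbf{closed geodesics in }\mathcal O\textbf{ with an indecomposable}\\ \textbf{local system},\text{ other than the pairs }(\ell_i,\mathrm{or})\end{matrix}\right\}\Big/\cong\quad\overset{1:1}{\longleftrightarrow}\quad\{\textbf{indecomposable }\Lambda\textbf{-modules}\}\big/\cong .$$

*The indecomposable projectives are the modules $M(\ell_i,k)$.*

Geodesics are primitive and unoriented. A local system is a finite-dimensional representation of the stabilizer of a lift, and $\mathrm{or}$ is the orientation character. The local systems are listed in §3.1, and the modules are written down in §5.3 and §5.4.

For a Jacobian algebra, $\mathcal O$ is the surface with a cone point of order $2$ at each puncture. Condition (H) then says that all valencies are at least $3$ and that each triangle has a vertex of valency at least $4$. Every closed punctured surface has such a triangulation, except the spheres with at most four punctures. In positive genus, start with one vertex and repeatedly subdivide a triangle into three. In genus zero, take a bipyramid. For (1.1), $\mathcal O$ is the sphere with cone points of orders $3,3,2\mu$.

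Our starting point is the work of Cho and Rho [CR]. They identify the band-type Cohen–Macaulay modules over $xyz=0$, classified in [BD], with closed geodesics carrying local systems on a pair of pants. To each geodesic they attach matrices of Laurent polynomials in the holonomy, and they reach higher rank by **substituting a Jordan block** for the variable. In their setting the classification is an input. Here none is available, so we run the substitution backwards. We attach a Laurent matrix to a morphism and a geodesic, and recover the local system from the torsion of its cokernel.

**Applications.** The Auslander–Reiten translation is $V\mapsto V\otimes\mathrm{or}$, which determines all Auslander–Reiten components (§6.1). Duality is the mirror image of the orbifold (§6.2). The $E$-invariant counts intersections (§6.3).

**Geometric interpretation of tameness.** Only finitely many closed geodesics cross the triangulation a bounded number of times, and each carries a one-parameter family of local systems in each rank. So Theorem 1.1 reproves tameness and names the families. No earlier classification of modules enters the proof.

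**Relation with other classifications.** The use of cone points of order two in place of punctures comes from [AP]. Periodicity and the ranks of the tubes were already known [Lad, Val, ES]. In symplectic geometry, the classification problem for Fukaya categories of closed surfaces was posed in [HKK] and addressed in [AS, PS]. Our category of geodesics is modelled on an ungraded Fukaya category, but it is defined by elementary formulas and we use no Floer theory. Its composition rule is that of the continuous cluster category [IT]. Section 4 adapts ideas from functorial filtrations [GP, CB] and persistence theory [BCB], and §5.2 follows the pattern of cluster-tilting theory [BMR, KR].

**Towards characteristic two.** We average over half-turns, so $2$ must be invertible. In particular, we do not classify the modular representations of generalized quaternion groups. Condition (H) also excludes the tetrahedral algebras and some other configurations with small weights.

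### 1.1. Proof of main theorem

The argument has two steps.

**I. A category of geodesics.** For any cocompact Fuchsian group, we define a category $\mathcal C$ whose indecomposable objects are the closed geodesics with an indecomposable local system (Lemma 3.2). We prove that every morphism extends to an exact sequence in both directions (Theorem 4.1), and that minimal exact sequences are $3$-periodic up to the twist $[1]=-\otimes\mathrm{or}$ (Proposition 4.5).

**II. From geodesics to modules.** The arcs of the triangulation give an object $T=\bigoplus_i(\ell_i,k)$ with $\operatorname{End}(T)^{\mathrm{op}}\cong\Lambda$ (Proposition 5.1). Step I yields an equivalence (Theorem 5.3)

$$\operatorname{Hom}(T,-):\ \mathcal C/[T[1]]\ \xrightarrow{\ \simeq\ }\ \operatorname{mod}\Lambda .$$

Put $M(\ell,V)=\operatorname{Hom}(T,(\ell,V))$. The indecomposables of the quotient are those of $\mathcal C$ other than the $(\ell_i,\mathrm{or})$, and Theorem 1.1 follows.

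Modules over $\Lambda$ are finite-dimensional left modules, paths are composed from left to right, and $*$ denotes the $k$-dual.

## 2. Weighted Surface Algebras and Their Orbifolds

In this section we recall the algebras (§2.1) and realize their quivers by tilings of the hyperbolic plane (§2.2).

### 2.1. The algebras

Let $Q$ be a finite connected quiver in which every vertex is the source of two arrows $\alpha,\bar\alpha$ and the target of two arrows. Let $f$ be a permutation of the arrows with $f^3=\mathrm{id}$, such that $f\alpha$ starts where $\alpha$ ends. Put $g\alpha=\overline{f\alpha}$.

Fix **weights** $\mu_\alpha\in\mathbb Z_{\ge1}$ and **parameters** $c_\alpha\in k^\times$, both constant on $g$-orbits. Let $q_\alpha$ be $\mu_\alpha$ times the length of the $g$-orbit of $\alpha$, and put

$$A_\alpha=\alpha\cdot g\alpha\cdots g^{q_\alpha-2}\alpha,\qquad B_\alpha=A_\alpha\cdot g^{q_\alpha-1}\alpha .$$

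Note that $g^{-1}\bar\alpha=f^2\alpha$.

**Definition 2.1** ([ES]; we also allow fewer than three vertices). The **weighted surface algebra** $\Lambda$ is the quotient of $kQ$ by the relations

$$\alpha\cdot f\alpha=c_{\bar\alpha}A_{\bar\alpha},\qquad \alpha\cdot f\alpha\cdot gf\alpha=0. \tag{2.1}$$

We assume throughout that

$$q_\alpha\ge3\quad\text{and}\quad\max(q_\alpha,q_{f\alpha},q_{f^2\alpha})\ge4\qquad\text{for all }\alpha. \tag{H}$$

In particular, the number $\chi=\frac12\sum_\alpha\big(\frac1{q_\alpha}-\frac13\big)$ is negative.

**Lemma 2.2.**

1. *$\dim\Lambda\le\sum_\alpha q_\alpha$.*
2. *Up to isomorphism, $\Lambda$ does not depend on the parameters.*
3. *If all weights are $1$ and $f$ fixes no arrow, then $\Lambda$ is the Jacobian algebra of the potential $\sum\alpha\cdot f\alpha\cdot f^2\alpha-\sum c_\alpha B_\alpha$, summed over $f$-orbits and $g$-orbits respectively.*

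*Proof.* Put $Z_\alpha=\alpha\cdot f\alpha\cdot gf\alpha$ and $Z'_\alpha=\alpha\cdot g\alpha\cdot fg\alpha$. The first relations in (2.1) alone give, up to nonzero scalars,

$$Z'_\alpha=Z_\alpha\cdot(\text{path of length }q_{f\alpha}-3),\qquad Z_\alpha=(\text{path of length }q_{f^2\alpha}-3)\cdot Z'_\gamma, \tag{2.2}$$

where $\gamma=g^{-2}f^2\alpha$.

(1) By (2.2), a path containing both an $f$-step and a $g$-step vanishes in $\Lambda$. Moreover

$$\alpha\cdot f\alpha\cdot f^2\alpha=c_\alpha B_\alpha=c_{\bar\alpha}B_{\bar\alpha}.$$

The path $B_{\bar\alpha}\alpha$ contains both kinds of step, so $B_\alpha\alpha=0$. Hence $\Lambda$ is spanned by the idempotents, the nontrivial initial subpaths of the $A_\alpha$, and one $B_\alpha$ for each vertex.

(2) Rescale each arrow by $r_\alpha\in k^\times$, subject to $r_\alpha r_{f\alpha}r_{f^2\alpha}=\Delta$ for all $\alpha$. This multiplies the parameter of a $g$-orbit $o$ by $\Pi_o/\Delta$, where $\Pi_o=\prod_{\alpha\in o}r_\alpha^{\mu_o}$. So it suffices to show that the characters $r_\alpha r_{f\alpha}r_{f^2\alpha}/\Delta$, one for each $f$-orbit $F$, and the characters $\Pi_o/\Delta$ are independent.

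A relation with exponents $a_F,b_o$ satisfies $3a_F/|F|+\mu_ob_o=0$ whenever $F$ meets $o$. By connectedness, $\mu_ob_o=\kappa$ is constant. The exponent of $\Delta$ then gives $0=\sum a_F+\sum b_o=2\kappa\chi$, so the relation is trivial.

(3) The cyclic derivatives are the first relations in (2.1). Modulo these, (2.2) makes $Z_\alpha$ a multiple of a path through $Z_\gamma$. This path is longer than $Z_\alpha$ unless $q_{f^2\alpha}=q_{f\gamma}=3$, in which case $\gamma=\bar\alpha$. If the next substitution also preserves length, then $q_\alpha=q_{f^2\bar\alpha}=3$ and $q_{f\alpha}=3$, contrary to (H). So $Z_\alpha$ vanishes in the completed Jacobian algebra. Long paths vanish in $\Lambda$ by the proof of (1), so the two algebras agree. ∎

From now on we take $c_\alpha=2$ for all $\alpha$.

### 2.2. The orbifold and its tiling

Take a triangle for each $f$-orbit of length three. For each arrow fixed by $f$, take the quotient of a triangle by its rotation of order three. Glue their sides according to the vertices of $Q$.

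We obtain a closed oriented surface whose edges are the vertices of $Q$ and whose corners are the arrows. The permutation $g$ turns a corner counterclockwise about its vertex. Make the vertex of a $g$-orbit $o$ a cone point of order $2\mu_o$. The resulting orbifold $\mathcal O$ has Euler characteristic $\chi<0$.

In the universal cover, the vertex of a corner $\alpha$ has degree $2q_\alpha\ge6$. The lifted triangulation is therefore simplicial, and it is already simplicial on some closed surface that is a finite Galois cover of $\mathcal O$.

By Thurston's theorem [Th, §13.7], a simplicial triangulation of a closed surface of genus at least two is the nerve of a circle packing in a hyperbolic metric, with uniquely determined radii. Uniqueness makes the deck group act by isometries. Thus $\mathcal O=\mathbb H^2/\Gamma$ for a cocompact Fuchsian group $\Gamma$, and $\mathbb H^2$ has a $\Gamma$-invariant tiling by geodesic triangles.

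The half-turn about each vertex lies in $\Gamma$, so edges continue straight through vertices. The edges therefore form a family $\mathcal T$ of complete geodesics, of which $q_\alpha$ pass through the vertex of a corner $\alpha$. No interior point of an edge has a nontrivial stabilizer. Hence the stabilizer of $m\in\mathcal T$ is the infinite dihedral group generated by the half-turns at the two ends of any of its edges. The orbits of $\Gamma$ on $\mathcal T$ are indexed by the vertices $i$ of $Q$, and we denote them by $\ell_i$.

**Lemma 2.3.** *A triangle bounded by three lines of $\mathcal T$ is a single tile.*

*Proof.* Give the tiles equilateral Euclidean metrics, and let $j\ge1$ denote the number of tiles at a corner of the triangle. The Gauss–Bonnet formula reads

$$\sum_{\text{interior vertices}}(6-2q)+\sum_{\text{vertices inside sides}}(3-q)+\sum_{\text{corners}}(3-j)=6 .$$

So $j=1$ at each corner and $q=3$ at all other vertices. The triangle is then flat and equilateral. If its side has length at least two, some tile contains no corner, which contradicts (H). ∎

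## 3. Category of Geodesics and Its Computation

In this section and the next, $\Gamma$ is any cocompact Fuchsian group. We define the category $\mathcal C$ (§3.2), find its almost split maps (§3.3), and express its morphisms as matrices (§3.4).

### 3.1. Lines and local systems

A **line** is a complete unoriented geodesic in $\mathbb H^2$. An **axis** is a line $\ell$ with infinite stabilizer $\Gamma_\ell$, which is then $\mathbb Z$ or $D_\infty$. Distinct axes share no endpoint. By cocompactness, a $\Gamma$-invariant set of lines is locally finite if and only if it is a finite union of orbits of axes. The stabilizer of an ordered pair of crossing lines has order at most two.

For crossing lines, let $\angle(m,n)\in(0,\pi)$ be the counterclockwise angle from $m$ to $n$. A triple $(m,n,p)$ of pairwise crossing lines is **positive** if its endpoints occur counterclockwise in the order $m,n,p,m,n,p$. This condition is invariant under cyclic permutations.

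A positive triple is either concurrent or bounds a triangle with interior angles $\angle(m,n)$, $\angle(n,p)$, $\angle(p,m)$. In both cases

$$\angle(m,n)+\angle(n,p)\le\angle(m,p). \tag{3.1}$$

A **local system** on an axis $\ell$ is a finite-dimensional representation of $\Gamma_\ell$. The indecomposable ones are uniserial, and they are as follows.

- If $\Gamma_\ell=\mathbb Z$, they are the Jordan blocks $J_r(\lambda)$ with $\lambda\in k^\times$.
- If $\Gamma_\ell=D_\infty$, they are the representations induced from $J_r(\lambda)$ for $\lambda\ne\pm1$, up to $\lambda\leftrightarrow\lambda^{-1}$, together with the two extensions to $D_\infty$ of each of $J_r(1)$ and $J_r(-1)$.

Since $2$ is invertible, Poincaré duality $H^i(\Gamma_\ell,N\otimes\mathrm{or})\cong H_{1-i}(\Gamma_\ell,N)$ holds for every $k\Gamma_\ell$-module $N$. In particular,

$$\operatorname{Ext}^1(V,W\otimes\mathrm{or})\cong\operatorname{Hom}(W,V)^* \tag{3.2}$$

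for local systems $V,W$. So each indecomposable $V$ has an almost split sequence $0\to V\otimes\mathrm{or}\to E\to V\to0$.

We will also use that *every subfunctor of $\operatorname{Hom}(-,W)$ on local systems is finitely generated*. By left exactness it is enough to treat simple $W$. The indecomposables mapping nontrivially to $W$ then form a chain of surjections, and a subfunctor is generated by its first nonzero value on this chain.

### 3.2. Objects and morphisms

**Definition 3.1.** An **object** $X$ of $\mathcal C$ is a $\Gamma$-equivariant family of finite-dimensional vector spaces $X_m$, indexed by lines, with locally finite support. We write $(\ell,V)$ for the object supported on $\Gamma\ell$ with fibre $V$ at $\ell$. We put $(\ell,V)[1]=(\ell,V\otimes\mathrm{or})$, and extend this to direct sums.

The **morphism space** has a diagonal, a crossing and a dual part:

$$\operatorname{Hom}(X,Y)=D(X,Y)\oplus C(X,Y)\oplus D(Y,X)^* .$$

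Here $D(X,Y)$ consists of the equivariant families $u_m:X_m\to Y_m$. The space $C(X,Y)$ consists of the equivariant families $u_{nm}:X_m\to Y_n$ indexed by pairs of crossing lines. Both are finite-dimensional. For $u\in C(X,Y)$ and $v\in C(Y,X)$, put

$$\langle v,u\rangle=\sum_{(m,n)\bmod\Gamma}\frac{\operatorname{tr}(v_{mn}u_{nm})}{|\Gamma_m\cap\Gamma_n|}.$$

**Composition** is defined by three rules.

- Diagonal morphisms act on all three parts in the natural way.
- For $u\in C(X,Y)$ and $v\in C(Y,Z)$, the crossing part of $vu$ is the finite sum
$$(vu)_{pm}=\sum_{n:\ (m,n,p)\text{ positive}}v_{pn}u_{nm}.$$
 Its dual part is the functional $a\mapsto\langle av,u\rangle$ on $D(Z,X)$, and its diagonal part is zero.
- All other products vanish.

**Lemma 3.2.** *These rules define a Hom-finite Krull–Schmidt category. Its indecomposables are the $(\ell,V)$ with $V$ indecomposable, and two of them are isomorphic exactly when they are isomorphic as equivariant families. There is a natural isomorphism*

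$$\operatorname{Hom}(X,Y)\cong\operatorname{Hom}(Y,X)^*. \tag{3.3}$$

*Proof.* Associativity needs checking only for three crossing morphisms $u,v,w$. For either bracketing, the crossing part is the sum over quadruples of pairwise crossing lines in counterclockwise order. For either bracketing, the dual part evaluated on $a$ is

$$\sum_{(m,n,p)\bmod\Gamma}\frac{\operatorname{tr}(a_mw_{mp}v_{pn}u_{nm})}{|\Gamma_m\cap\Gamma_n\cap\Gamma_p|},$$

where the sum runs over positive triples.

The crossing and dual parts form an ideal. The angles between crossing lines in the support of $X$ are bounded below, so (3.1) shows that this ideal is nilpotent in $\operatorname{End}(X)$. The statements about indecomposables follow.

Define the trace of an endomorphism by evaluating its dual part on the identity. The pairing $\langle\,,\rangle$ is symmetric, and it is nondegenerate because $2$ is invertible. So the trace of a composition is a symmetric nondegenerate pairing, which gives (3.3). ∎

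Call a complex in $\mathcal C$ **exact** if every functor $\operatorname{Hom}(G,-)$ makes it exact. By (3.3), this is equivalent to exactness under every $\operatorname{Hom}(-,G)$. In an exact sequence $X'\to X\to Y$, the first map is a **weak kernel** of the second, and the second is a **weak cokernel** of the first.

### 3.3. Almost split maps

Write $\operatorname{rad}$ for the radical of $\mathcal C$.

**Lemma 3.3.** *Let $Y=(\ell,V)$ be indecomposable, and let $Y[1]\to E\to Y$ be the diagonal morphisms given by the almost split sequence of $V$. This sequence is exact in $\mathcal C$. For every object $G$:*

1. *the image of $\operatorname{Hom}(G,E)\to\operatorname{Hom}(G,Y)$ is $\operatorname{rad}(G,Y)$;*
2. *the image of $\operatorname{Hom}(E,G)\to\operatorname{Hom}(Y[1],G)$ is $\operatorname{rad}(Y[1],G)$.*

*Proof.* Diagonal morphisms preserve the three parts, so we treat them separately. The functors $C(G,-)$ and $C(-,G)$ are exact on local systems, since crossing pairs have stabilizers of order at most two. The diagonal parts are left exact, and their images are the radicals by the almost split property. The dual parts are right exact. ∎

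### 3.4. Matrices on the strip

Identify $\partial\mathbb H^2$ with $\mathbb R/\mathbb Z$, oriented counterclockwise. A point of the **strip**

$$\mathbb S=\{(a,b)\in\mathbb R^2: a<b<a+1\}$$

determines the line with endpoints $a,b$. The space of lines is the quotient of $\mathbb S$ by $\sigma(a,b)=(b,a+1)$. We use the same letter for a point and its line. A compact subset of $\mathbb S$ contains finitely many points of the support of any object.

Order $\mathbb S$ coordinatewise, and write $x\ll x'$ if both inequalities are strict. For $x=(a,b)$, put

$$R(x)=[a,b)\times[b,a+1),\qquad R^+(x)=(a,b]\times(b,a+1].$$

Their common interior parametrizes the lines crossing $x$. If $m\le n$ both lie in $R(x)$, or both in $R^+(x)$, then $n\in R(m)$. The map $\sigma$ and the lifts of elements of $\Gamma$ preserve all of this structure.

A morphism $u:X\to Y$ has entries $u_{nm}:X_m\to Y_n$ for $n\in R(m)$. These are its diagonal part if $n=m$, its crossing part if the lines cross, and zero otherwise. The composition rule gives

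$$(vu)_{pm}=\sum_{m\le n\le p}v_{pn}u_{nm}\qquad(p\in R(m)).$$

We therefore obtain functors

$$P_X(x)=\prod_{m\in R(x)}X_m,\qquad P^+_X(x)=\bigoplus_{m\in R^+(x)}X_m,$$

on which $u$ acts by matrices $u(x)$ and $u^+(x)$. The rows of $u(x)$ and the columns of $u^+(x)$ are finite, because the relevant order intervals are compact.

For $x\le x'$, let $\rho:P_X(x')\to P_X(x)$ keep the coordinates in $R(x')\cap R(x)$ and set the others to zero. These maps are compatible with composition. For $x\ll x'$, define $\rho^+:P_X(x')\to P^+_X(x)$ in the same way, noting that only finitely many coordinates survive. Both maps commute with morphisms. Indeed, the common part of the two rectangles is closed downwards in the source rectangle and closed upwards in the target rectangle.

If $\ell$ is an axis, then $P^+_X(\ell)$ is the sum of the $X_m$ with $m$ crossing $\ell$ and of the space $X_\ell$, placed at $\sigma\ell$. It is a finitely generated $k\Gamma_\ell$-module.

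**Lemma 3.4** (Substitution). *For $Z=(\ell,V)$,*

$$\operatorname{Hom}(Z,X)=\operatorname{Hom}_{\Gamma_\ell}(V,X_\ell)\oplus H_0\big(\Gamma_\ell,V^*\otimes P^+_X(\ell)\big).$$

*Composition with $u:X\to Y$ preserves the second summand and acts on it by $1\otimes u^+(\ell)$.*

*Proof.* Let $\theta\in V^*$. For $v\in X_m$ with $m$ crossing $\ell$, send $\theta\otimes v$ to the sum of the $\Gamma_\ell$-translates of the corresponding map $V\to X_m$. For $v\in X_\ell$, send $\theta\otimes v$ to the functional $a\mapsto\theta(av)$. This identifies the second summand with $C(Z,X)\oplus D(X,Z)^*$.

If $w$ corresponds to $\theta\otimes v$ with $m$ crossing $\ell$, then $\langle h,w\rangle=\theta(h_{\ell m}v)$ for all $h\in C(X,Z)$. So the dual part of $uw$ corresponds to $\theta\otimes u_{\ell m}v$, which is the row $\sigma\ell$ of $u^+(\ell)$. The other components follow directly from the definitions. ∎

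When $\Gamma_\ell=\mathbb Z$ and $\ell$ lies in neither support, $u^+(\ell)$ is a matrix of Laurent polynomials. The lemma then says that $\operatorname{Hom}(Z,u)$ is obtained by substituting the holonomy for the variable, as in [CR].

## 4. Weak Kernels from Laurent Polynomial Matrices

The purpose of this section is the following theorem.

**Theorem 4.1.** *Every morphism in $\mathcal C$ has a weak kernel and a weak cokernel.*

We first show that the kernel of a morphism needs generators along only finitely many closed geodesics (§4.1). We then find these generators (§4.2) and prove that they suffice (§4.3). Periodicity is deduced in §4.4.

Fix $\varphi:X\to Y$. For $x\in\mathbb S$, put

$$K(x)=\ker\varphi(x),\qquad K^>(x)=\sum_{x'\ge x,\ x'\ne x}\rho K(x'),\qquad N(x)=K(x)/K^>(x).$$

We view $K(x)$ as the solution space of a linear system whose unknowns and equations are indexed by points of $R(x)$. A point is **relevant** if it lies in the support of $X$ or $Y$.

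### 4.1. Discreteness of generators

**Lemma 4.2.** *The lines with $N(x)\ne0$ form a finite union of orbits of axes.*

*Proof.* This set is $\Gamma$-invariant, so it suffices to prove that it is locally finite. Given $x_0\in\mathbb S$, choose an open neighbourhood $I\times J$ and numbers $a_*,b_*$ with

$$\sup I<a_*<\inf J,\qquad \sup J<b_*<\inf I+1.$$

We show that $N(a,b)=0$ for $(a,b)\in I\times J$ with $b$ outside a finite set. The same statement at $\sigma x_0$ treats the coordinate $a$, and the lemma follows.

Cut $R(a,b)$ into four rectangles:

$$\begin{aligned}\mathrm{NW}&=[a,a_*)\times[b_*,a+1),&\quad \mathrm{NE}&=[a_*,b)\times[b_*,a+1),\\ \mathrm{SW}&=[a,a_*)\times[b,b_*),&\quad \mathrm{SE}_b&=[a_*,b)\times[b,b_*).\end{aligned}$$

Equations in $\mathrm{SW}\cup\mathrm{NW}$ involve no unknowns from $\mathrm{SE}_b$. Equations in $\mathrm{SE}_b$ involve only unknowns from $\mathrm{SW}\cup\mathrm{SE}_b$.

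As $(a,b)$ varies in $I\times J$, the rectangles $\mathrm{SW}$ and $\mathrm{NE}$ stay in a compact subset of $\mathbb S$. So they contain finitely many relevant points altogether. Remove the coordinates of these points from $J$, and let $J'$ be one of the remaining intervals. Let $\mathcal W$ and $\mathcal E$ be the sets of relevant points that lie in $\mathrm{SW}$ and $\mathrm{NE}$, respectively, for some $a\in I$. They do not depend on $b\in J'$.

A *partial solution at $b$* is a vector $v$ on $\mathcal W\cup\mathrm{SE}_b$ satisfying the equations indexed by $\mathrm{SE}_b$. Its *state* consists of $v|_{\mathcal W}$ and the finite sums

$$\sum_{m\in\mathrm{SE}_b,\ m\le n}\varphi_{nm}v_m\qquad(n\in\mathcal E).$$

The states form a subspace $S_b$ of a fixed finite-dimensional space.

Let $b<b'$ in $J'$. Restrict a partial solution at $b'$ to $\mathcal W\cup(\mathrm{SE}_b\cap\mathrm{SE}_{b'})$ and extend by zero. The result is a partial solution at $b$ with the same state, for two reasons.

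- The discarded points have first coordinate at least $b$, so they lie below no point of $\mathrm{SE}_b\cup\mathcal E$.
- The new equations have second coordinate less than $b'$, so they involve no nonzero coordinate of the vector.

Thus $S_{b'}\subseteq S_b$. For all but finitely many $b\in J'$, there is therefore $b'>b$ in $J'$ with $S_{b'}=S_b$.

Take such $b,b'$, and let $v\in K(a,b)$. Replace its part on $\mathrm{SE}_b$ by that of a partial solution at $b'$ with the same state. The result is an element $v'\in K(a,b')$. The difference $v-\rho v'$ is a partial solution at $b$ with zero state. It therefore belongs to $K(a',b)$ for every $a'\in I$, and in particular for some $a'>a$. Hence $v\in K^>(a,b)$. ∎

### 4.2. Periodic case

**Lemma 4.3.** *Let $\ell=(a,b)$ be an axis.*

1. *Each $u\in\ker\varphi^+(\ell)$ belongs to $K(x')$ for all $x'\gg\ell$ sufficiently close to $\ell$.*
2. *There is a morphism $\psi:(\ell,V')\to X$ with $\varphi\psi=0$ and $K(\ell)=\operatorname{im}\psi(\ell)+K^>(\ell)$.*
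3. *If $\ell$ is not relevant and $N(\ell)=0$, then $\operatorname{coker}\varphi^+(\ell)$ has no nonzero finite-dimensional submodule.*

*Proof.* (1) For $x'$ close to $\ell$, the finite support of $u$ lies in $R(x')$. An equation of $R(x')$ involving a point $m$ of this support lies in the order interval $[m,\sigma x']$. These compact intervals decrease to $[m,\sigma\ell]\subset R^+(\ell)$. So for $x'$ close enough, all relevant equations involving $u$ are equations of $\varphi^+(\ell)$.

(2) Let $t$ generate the translations in $\Gamma_\ell$ and move points from $a$ towards $b$. Put $A=k[t^{\pm1}]$, and let $\hat A=k^{\mathbb Z}$ be the divisible $A$-module of two-sided series.

The sums of the $X_m$ and of the $Y_m$ over lines crossing $\ell$ are free $A$-modules of finite rank. Let $\Phi$ be the Laurent matrix between them defined by $\varphi$. The elements of $K(\ell)$ with zero coordinate at $\ell$ form $\ker(1_{\hat A}\otimes\Phi)$, which has finite codimension in $K(\ell)$. The Smith normal form gives

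$$\ker(1_{\hat A}\otimes\Phi)=(\hat A\otimes_A\ker\Phi)\oplus\bigoplus_j\ker(d_j:\hat A\to\hat A), \tag{4.1}$$

where the $d_j$ are the nonzero invariant factors of $\Phi$. Thus $\hat A\otimes\ker\Phi$ is a divisible submodule of finite codimension in $K(\ell)$. It has a finite-dimensional $A$-module complement, which is contained in a finite-dimensional $\Gamma_\ell$-submodule $V\subset K(\ell)$.

We claim that $\hat A\otimes\ker\Phi\subset K^>(\ell)$. Choose $0\ne h\in A$ annihilating $Y_\ell$. Then $h\ker\Phi\subset\ker\varphi^+(\ell)$. Since $h\hat A=\hat A$, it is enough to treat sums $\sum_{j\in\mathbb Z}\xi_jt^ju$ with $\xi_j\in k$ and $u\in h\ker\Phi$.

By (1), $u\in K(x')$ for some $x'=(a',b')\gg\ell$ close to $\ell$. Lift $t$ to $\mathbb R$ so that it fixes $a$ and $b$. Then

$$t^jx'\ge(a',b)\quad(j\ge0),\qquad t^jx'\ge(a,b')\quad(j<0).$$

Each equation is finite, so solution spaces are closed under locally finite sums. The half of the sum with $j\ge0$ therefore comes from $K(a',b)$, and the other half comes from $K(a,b')$. This proves the claim, so $K(\ell)=V+K^>(\ell)$.

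The inclusion $V\subset P_X(\ell)$ defines the diagonal and crossing parts of a morphism $\psi_0:(\ell,V)\to X$, whose dual part we take to be zero. Since $V\subset K(\ell)$, the composite $\varphi\psi_0$ has only a dual part. By (3.2), this is a class in $\operatorname{Ext}^1(V,Y_\ell\otimes\mathrm{or})$.

Let $\pi:V'\to V$ be the surjection in the corresponding extension, and put $\psi=\psi_0\pi$. Pullback along $\pi$ kills the class, so $\varphi\psi=0$. The column of $\psi(\ell)$ indexed by $\ell$ has image $V$.

(3) Here $\varphi^+(\ell)=\Phi$, and (4.1) is all of $K(\ell)$. Let $x'\ge\ell$ with $x'\ne\ell$. An element of $\rho K(x')$ vanishes near at least one end of $\ell$. Its coordinates in any $A$-basis are one-sided series, and no nonzero one-sided series is killed by $d_j$. Hence $K^>(\ell)\subset\hat A\otimes\ker\Phi$. If $N(\ell)=0$, all the $d_j$ are therefore units. ∎

### 4.3. Proof of the theorem

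Take the sum of the morphisms in Lemma 4.3(2) over the finitely many orbits in Lemma 4.2. We obtain $\psi:X'\to X$ with $\varphi\psi=0$ and

$$K(y)=\operatorname{im}\psi(y)+K^>(y)\qquad\text{for all }y\in\mathbb S. \tag{4.2}$$

**Lemma 4.4.** *If $x\ll x'$, then $\rho K(x')\subset\operatorname{im}\psi(x)$.*

*Proof.* Let $F$ be the finite set of relevant points in $R(x)\cap R(x')$, and put $X_F=\bigoplus_{m\in F}X_m$. For all $y\ge x'$, the map $\rho:P_X(y)\to P_X(x)$ takes values in $X_F$.

Suppose the assertion fails. Choose a functional $\theta$ on $X_F$ that vanishes on $X_F\cap\operatorname{im}\psi(x)$ but not on $\rho K(x')$, and put

$$\Omega=\{y\ge x':\theta\rho\ne0\text{ on }K(y)\}.$$

This set is nonempty and closed downwards in $\{y\ge x'\}$. It is relatively compact, since each of its points lies below a point of $F$.

It is also closed. A limit $y$ of points of $\Omega$ is a limit of points $y_j\le y$ of $\Omega$, obtained by taking coordinatewise minima. Consider the system

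$$\varphi(y)v=0,\qquad\theta\rho(v)=1.$$

Each equation has finitely many unknowns. By local finiteness and the half-open shape of the rectangles, each equation coincides with the corresponding one for $y_j$ when $j$ is large. So every finite subsystem is solvable. No finite linear combination of the equations then reads $0=1$, so the whole system is solvable and $y\in\Omega$.

Choose a maximal $y\in\Omega$. The functional $\theta\rho$ vanishes on $K^>(y)$ by maximality, and on $\operatorname{im}\psi(y)$ by the choice of $\theta$. This contradicts (4.2). ∎

*Proof of Theorem 4.1.* Let $\mathcal K$ be the kernel of $\operatorname{Hom}(-,\varphi)$. A weak kernel amounts to a finite set of generators of this functor.

Fix an axis $\ell$. We first show that

$$\ker\varphi^+(\ell)=\operatorname{im}\psi^+(\ell). \tag{4.3}$$

Let $u$ belong to the left side. By Lemma 4.3(1), there are $\ell\ll x\ll x'$ such that $u$ belongs to both $K(x)$ and $K(x')$. Lemma 4.4 gives $u=\psi(x)w$ for some $w$. Hence $u=\psi^+(\ell)\rho^+w$. The reverse inclusion follows from $\varphi\psi=0$.

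Using Lemma 3.4, filter $\mathcal K(\ell,V)$ functorially in $V$:

$$\mathcal K_0(V)\subset\mathcal K_1(V)\subset\mathcal K(\ell,V).$$

Here $\mathcal K_1(V)$ consists of the elements with zero diagonal part, and $\mathcal K_0(V)$ is the image of $H_0(\Gamma_\ell,V^*\otimes\ker\varphi^+(\ell))$. The three layers are handled as follows.

- By (4.3), every element of $\mathcal K_0(V)$ factors through $\psi$.
- The long exact homology sequence makes $\mathcal K_1(V)/\mathcal K_0(V)$ a quotient of
$$H_1\big(\Gamma_\ell,V^*\otimes\operatorname{coker}\varphi^+(\ell)\big)\cong\operatorname{Hom}_{\Gamma_\ell}(V,W\otimes\mathrm{or}),$$
 where $W$ is the largest finite-dimensional submodule of the cokernel. So this layer is a finitely generated functor of $V$.
- The quotient $\mathcal K(\ell,V)/\mathcal K_1(V)$ is a subfunctor of $\operatorname{Hom}_{\Gamma_\ell}(V,X_\ell)$. It is finitely generated by §3.1.

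By Lemma 4.3(3), the last two layers vanish unless $\ell$ is relevant or $N(\ell)\ne0$. Only finitely many orbits of axes are of this kind. So $\psi$ and finitely many further morphisms generate $\mathcal K$.

Finally, dualizing all vector spaces identifies $\mathcal C^{\mathrm{op}}$ with the category defined by the opposite orientation of $\mathbb H^2$. This gives weak cokernels. ∎

### 4.4. Periodicity of exact sequences

A morphism $u$ is **right minimal** if $uv\ne0$ for every nonzero split monomorphism $v$. It is **left minimal** if the dual condition holds. A *minimal* weak kernel is a right minimal one, and a *minimal* weak cokernel is a left minimal one. By Theorem 4.1 and the Krull–Schmidt property, both exist and are unique up to isomorphism. Note that a weak cokernel of a radical morphism is right minimal.

**Proposition 4.5.** *Let $\varphi:G_1\to G_2$ be left and right minimal, with minimal weak kernel $G_0\to G_1$ and minimal weak cokernel $G_2\to G_3$. Then $G_3\cong G_0[1]$.*

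*Proof.* Let $\mathcal K$ and $\mathcal F$ be the kernel and cokernel of $\operatorname{Hom}(-,\varphi)$. Take $Y[1]\to E\to Y$ as in Lemma 3.3. Since $\operatorname{Hom}(-,G_0)$ is the projective cover of $\mathcal K$, the multiplicity of $Y[1]$ in $G_0$ is

$$\dim\operatorname{coker}\big(\mathcal K(E)\to\mathcal K(Y[1])\big).$$

By the dual statement and (3.3), the multiplicity of $Y$ in $G_3$ is

$$\dim\ker\big(\mathcal F(Y)\to\mathcal F(E)\big).$$

For $i=1,2$, Lemma 3.3 gives short exact sequences

$$0\to\operatorname{Hom}(Y,G_i)/L_i\to\operatorname{Hom}(E,G_i)\to\operatorname{rad}(Y[1],G_i)\to0,$$

where $L_i$ is the annihilator of $\operatorname{rad}(G_i,Y)$ under (3.3).

Right minimality gives $\mathcal K(Y[1])\subset\operatorname{rad}(Y[1],G_1)$. Left minimality says that every $h:G_2\to Y$ with $h\varphi=0$ is radical. Taking annihilators, we see that $L_2$ lies in the image of $\operatorname{Hom}(Y,\varphi)$. The snake lemma therefore yields an exact sequence

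$$\mathcal K(E)\to\mathcal K(Y[1])\to\mathcal F(Y)\to\mathcal F(E).$$

So the two multiplicities agree. ∎

## 5. Modules from Geodesics with a Local System

We return to the group $\Gamma$ and the lines $\mathcal T$ of §2.2. Let $T=\bigoplus_i(\ell_i,k)$. We compute its endomorphism algebra (§5.1), prove the equivalence with the module category (§5.2), and write down the modules (§5.3, §5.4).

### 5.1. The endomorphism algebra

**Proposition 5.1.** $\operatorname{End}(T)^{\mathrm{op}}\cong\Lambda$.

*Proof.* The diagonal part has a basis of idempotents $e_i$. Let $z_i$ be the dual basis of the dual part.

Orbits of ordered crossing pairs $(m,n)$ in $\mathcal T$ are indexed by pairs $(\alpha,j)$ with $1\le j<q_\alpha$. Here $\alpha$ is the corner starting at $m$ at the crossing point, and $n$ is $j$ steps counterclockwise from $m$. The two possible corners are exchanged by the half-turn, so $\alpha$ is well defined. Let $u_{\alpha,j}$ have entry $1$ on this orbit and $0$ elsewhere. These elements form a basis of the crossing part, so

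$$\dim\operatorname{End}(T)=\sum_\alpha q_\alpha .$$

By Lemma 2.3, a positive triple in $\mathcal T$ is either concurrent or bounds a tile. Write products from left to right. The two arrows that can follow $u_{\alpha,j}$ are $g^j\alpha$ and $\overline{g^j\alpha}$.

For $g^j\alpha$, only concurrent triples and the dual part contribute. We get

$$u_{\alpha,j}\,u_{g^j\alpha,1}=\begin{cases}u_{\alpha,j+1}&\text{if }j<q_\alpha-1,\\ \tfrac12z_i&\text{if }j=q_\alpha-1,\end{cases}$$

where $i$ is the source of $\alpha$.

For $\overline{g^j\alpha}$, only tiles contribute. So the product vanishes if $j\ge2$. If $j=1$, the second arrow is $f\alpha$. The two outer lines then cross at the third vertex of the tile, and they form a pair of class $(\bar\alpha,q_{\bar\alpha}-1)$. Each such pair arises from exactly two tiles, which are exchanged by the half-turn at that vertex. Hence

$$u_{\alpha,1}\,u_{f\alpha,1}=2\,u_{\bar\alpha,\,q_{\bar\alpha}-1}.$$

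Thus $\alpha\mapsto u_{\alpha,1}$ satisfies the first relations in (2.1) with $c_\alpha=2$. It satisfies the second ones because $q_{\bar\alpha}-1\ge2$ and $gf\alpha=\overline{f^2\alpha}$. The resulting map $\Lambda\to\operatorname{End}(T)^{\mathrm{op}}$ is surjective, and it is bijective by Lemma 2.2(1). ∎

### 5.2. The equivalence

**Lemma 5.2.** *$\operatorname{Hom}(T,Z[1])=0$ if and only if $Z\in\operatorname{add}T$.*

*Proof.* There are no nonzero diagonal maps between $T$ and $T[1]$ in either direction. Each crossing of two lines of $\mathcal T$ is fixed by a half-turn, which acts by $1$ on $T$ and by $-1$ on $T[1]$. So $\operatorname{Hom}(T,T[1])=0$.

Conversely, let $Z=(\ell,V)\ne0$ satisfy $\operatorname{Hom}(T,Z[1])=0$. If $\ell\notin\mathcal T$, then $\ell$ crosses the interior of an edge. This crossing has trivial stabilizer and contributes a nonzero morphism, which is a contradiction.

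So $\ell\in\mathcal T$. The crossings at each vertex of $\ell$ show that the half-turn there has no invariants on $V\otimes\mathrm{or}$. It therefore acts trivially on $V$. These half-turns generate $\Gamma_\ell$, so $V$ is trivial. ∎

**Theorem 5.3.** *The functor $H=\operatorname{Hom}(T,-):\mathcal C\to\operatorname{mod}\Lambda$ is full and essentially surjective. Its kernel is the ideal $[T[1]]$ of morphisms factoring through $\operatorname{add}T[1]$.*

*Proof.* The functor identifies $\operatorname{add}T$ with the projective modules.

*Essential surjectivity.* Let $M$ be indecomposable and non-projective. Its minimal projective presentation comes from a morphism $\varphi:T_1\to T_0$ in $\operatorname{add}T$ that is radical, right minimal and left minimal.

Let $u:T_0\to X$ be the minimal weak cokernel of $\varphi$. Then $u$ is minimal on both sides, and $\varphi$ is its minimal weak kernel. Proposition 4.5 gives an exact sequence

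$$T_1\xrightarrow{\ \varphi\ }T_0\xrightarrow{\ u\ }X\xrightarrow{\ v\ }T_1[1]. \tag{5.1}$$

Since $H(T_1[1])=0$, we obtain $HX\cong M$.

*Every object occurs in a sequence (5.1).* We may assume that $X$ is indecomposable. The assertion is trivial for $X$ in $\operatorname{add}T$ or $\operatorname{add}T[1]$, so we exclude these cases. Then $HX\ne0$ by Lemma 5.2.

Let $u:T_0\to X$ correspond to the projective cover of $HX$. It is right minimal and radical. It is also left minimal, since $u\ne0$ and $X$ is indecomposable. Let $Z\to T_0$ be its minimal weak kernel. By Proposition 4.5, its minimal weak cokernel has the form $v:X\to Z[1]$.

The morphism $v$ is again minimal on both sides, and its minimal weak kernel is $u$. A second application of the proposition gives an exact sequence

$$X\xrightarrow{\ v\ }Z[1]\to T_0[1].$$

Now $Hv=0$ because $Hu$ is surjective, and $H(T_0[1])=0$. Hence $H(Z[1])=0$, and Lemma 5.2 gives $Z\in\operatorname{add}T$.

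*Fullness and kernel.* Use (5.1) for $X$. A homomorphism $HX\to HY$ corresponds to a morphism $w:T_0\to Y$ with $w\varphi=0$. By exactness, $w$ factors through $u$, which proves fullness. If $w':X\to Y$ satisfies $Hw'=0$, then $w'u=0$, so $w'$ factors through $v$. Conversely, $H$ kills $T[1]$. ∎

### 5.3. Canonical form of modules

Suppose that $\ell\notin\mathcal T$. Then $M(\ell,V)$ has only a crossing part:

$$M(\ell,V)=\big\{\xi:\{m\in\mathcal T\text{ crossing }\ell\}\to V\ \big|\ \xi\text{ is }\Gamma_\ell\text{-equivariant}\big\}.$$

The component at the vertex $i$ consists of the functions supported on $\Gamma\ell_i$. An arrow acts by counting triangles:

$$(\alpha\xi)(m)=\sum_n\xi(n). \tag{5.2}$$

The sum runs over the lines $n\in\mathcal T$ such that $(m,n)$ has class $(\alpha,1)$ and $(m,n,\ell)$ is positive.

If $\Gamma_\ell=\mathbb Z$, choose representatives of the crossings in one period. Then (5.2) gives matrices of Laurent polynomials in $\lambda$ for $V=J_1(\lambda)$. Substituting $J_r(\lambda)$ for $\lambda$ gives the modules of higher rank. The dimension at $i$ is $r$ times the number of crossings with the arc $i$.

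If $\Gamma_\ell=D_\infty$, the geodesic is an arc between two punctures. Each line through an end of this arc contributes the invariants of the half-turn at that end.

**Example 5.4.** Let $\ell$ extend the other diagonal of the quadrilateral formed by the two tiles along an edge of class $i$. Suppose that $q$ and $q'$ lines of $\mathcal T$ pass through the ends of this diagonal. Then $M(\ell,\mathrm{or})$ is the simple module at $i$, while $M(\ell,k)$ has dimension $1+q+q'$.

### 5.4. Degenerate case

For $\ell=\ell_i$, the same crossing part is present. The component at $i$ has the additional summands

$$\operatorname{Hom}_{\Gamma_\ell}(k,V)\oplus\operatorname{Hom}_{\Gamma_\ell}(V,k)^*,$$

on which the action is given by Definition 3.1. They vanish unless the uniserial module $V$ has trivial socle or trivial top.

For $V=k$ we get the projective module at $i$, and for $V=\mathrm{or}$ we get zero. This is parallel to the degenerate case of [CR], where one family has its rank shifted by one.

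## 6. Applications

### 6.1. Orientation character and Auslander–Reiten translation

**Proposition 6.1.** *If $M(\ell,V)$ is indecomposable and non-projective, then*

$$\tau M(\ell,V)\cong M(\ell,V\otimes\mathrm{or}).$$

*Its almost split sequence is the image of the almost split sequence of $V$.*

*Proof.* Put $Y=(\ell,V)$. Neither $Y$ nor $Y[1]$ lies in $\operatorname{add}T$. Lemma 3.3 and (3.3) therefore give a short exact sequence

$$0\to H(Y[1])\to HE\to HY\to0 .$$

By Lemma 3.3(1) and Theorem 5.3, the last map is right almost split. The first term is indecomposable. ∎

Consequently, each geodesic with stabilizer $\mathbb Z$ gives a family of homogeneous tubes indexed by $k^\times$. Each geodesic with stabilizer $D_\infty$ gives homogeneous tubes indexed by $\lambda+\lambda^{-1}\ne\pm2$, together with two stable tubes of rank two. There are no other components of the stable Auslander–Reiten quiver.

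### 6.2. Mirror image and dual of modules

By (3.3),

$$M(\ell,V)^*\cong\operatorname{Hom}\big((\ell,V),T\big).$$

Apply the duality used at the end of §4.3. It identifies this $\Lambda^{\mathrm{op}}$-module with $M(\ell,V^*)$, formed on the oppositely oriented orbifold. This is the analogue of the relation between flips and duals in [CR].

### 6.3. Intersections and the $E$-invariant

**Proposition 6.2.** *Let $X,Y$ be indecomposable objects outside $\operatorname{add}(T\oplus T[1])$, and put $M=HX$ and $M'=HY$. Then*

$$\dim\operatorname{Hom}_\Lambda(M,\tau M')+\dim\operatorname{Hom}_\Lambda(M',\tau M)=\dim\operatorname{Hom}(X,Y[1]).$$

*For two distinct geodesics with stabilizer $\mathbb Z$, this number is their geometric intersection number times the product of the ranks.*

*Proof.* We follow the argument of [Pal]. Counterclockwise rotation identifies the orientations of two crossing lines. These identifications are multiplicative on positive triples, and rotating from $m$ to $n$ and on to $m$ gives $-1$. So $[1]$ becomes an involutive autoequivalence if it acts on crossing parts through these identifications and on dual parts by $-1$.

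By Theorem 5.3 and Proposition 6.1,

$$\operatorname{Hom}(X,Y[1])\big/[T[1]]\cong\operatorname{Hom}_\Lambda(M,\tau M').$$

Under (3.3), the annihilator of $[T[1]](X,Y[1])$ consists of the morphisms $w:Y[1]\to X$ with $\operatorname{Hom}(T[1],w)=0$. Equivalently, $H(w[1])=0$. Hence $[T[1]](X,Y[1])$ has the same dimension as the image of $\operatorname{Hom}(Y,X[1])$ under $H$. This image is $\operatorname{Hom}_\Lambda(M',\tau M)$.

In the last assertion only the crossing part occurs, and every crossing has trivial stabilizer. ∎
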